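\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks
\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Rem}[Thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\XX}{\mathbb X}
\newcommand{\YY}{\mathbb Y}
\newcommand{\DD}{\mathbb D}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\LL}{\mathbf L}
\newcommand{\dd}{\mathbf d}
\newcommand{\sv}{\mathsf v}
\newcommand{\mr}{\mathring}
\newcommand{\mc}{\mathcal}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title[Planar bores for the free boundary Navier--Stokes equations]
{Existence and Nonlinear Stability of Planar Bores for the 3-D Free Boundary Navier--Stokes Equations}
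\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary: 35Q30; Secondary 35R35, 35C07, 35B35, 76E17}
\keywords{Free boundary Navier--Stokes equations, inclined flow, bores, large-time behavior, anti-derivatives}

\begin{abstract}
We study a layer of viscous incompressible liquid with surface tension that runs down an inclined plane with a no-slip bottom. We prove that any two uniform flows, the deeper one upstream, are joined by a traveling bore when the slope is gentle enough. The ratio of the two depths is arbitrary. We also prove that this bore is nonlinearly asymptotically stable under three-dimensional (3-D) perturbations that are periodic across the slope. The perturbation may carry mass, which determines the final position of the bore, and the convergence is exponential for exponentially localized data. The physical energy controls the velocity and the gradient of the surface, but not the long waves that the bore compresses. We estimate these through the anti-derivative of the transversal average of the depth, for which the momentum equation yields a convection-diffusion law with a small remainder. The Poincar\'e inequality controls the other transversal modes. As far as we know, no bore had been shown to be stable for the free boundary Navier--Stokes equations.
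\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
The subject of this paper is the 3-D free boundary Navier--Stokes system on an inclined plane,
\begin{align}\label{ns}
\left\{\begin{aligned}
&u_t+u\cdot\nabla u=\dv(2\DD u-pI)+\e e_1-e_3,\quad \dv u=0&&\text{for }0<x_3<h,\\
&(2\DD u-pI)N=\sigma\mc H(h)N,\quad h_t=u\cdot N&&\text{on }x_3=h,\\
&u=0&&\text{on }x_3=0.
\end{aligned}\right.
\end{align}
Here $u$ is the velocity, $\DD u$ its symmetric gradient and $p$ the pressure. The depth $h(t,x_1,x_2)$ is defined on $\Sigma:=\R\times\T$, where $\T:=\R/L\mathbb Z$, and
\[
N=(-\nabla h,1),\qquad \mc H(h)=\dv\frac{\nabla h}{\sqrt{1+|\nabla h|^2}}.
\]
The units are such that the density, the viscosity and the normal component of gravity equal one. The constant $\sigma>0$ is the surface tension, and $\e>0$ is the tangent of the angle of inclination.

For each constant $h>0$, system \eqref{ns} has the Nusselt solution
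\begin{align}\label{nusselt}
u=\e\big(hx_3-\tfrac12x_3^2\big)e_1,\qquad p=h-x_3,
\end{align}
whose flux is $\e h^3/3$. A \emph{bore} is a traveling wave that tends to the Nusselt flows of two different depths $h_\pm$ as $x_1\to\pm\infty$. By conservation of mass its speed must be
\begin{align}\label{speed}
s=\e\bar c,\qquad \bar c:=\tfrac13(h_-^2+h_-h_++h_+^2).
\end{align}
We ask whether \eqref{ns} has bores, and whether they are stable.

\subsection{Literature}
We recall first what is known for viscous surface flows, and then the methods for viscous shocks on which we draw.

\smallskip
For a horizontal layer with surface tension, Beale \cite{Be} constructed global solutions near rest. We use two of his devices, a change of variables that preserves the divergence and the Laplace transform in time. On an incline, Benjamin \cite{Bj} and Yih \cite{Yih} found the threshold for long-wave instability of \eqref{nusselt}. Nonlinear stability of uniform flows was proved by Nishida, Teramoto and Win \cite{NTW} and by Tice \cite{Ti} for periodic perturbations, and by Uecker \cite{Ue} for localized ones. Leoni and Tice \cite{LT} and Koganemaru and Tice \cite{KT} constructed traveling waves sustained by moving forces. None of these works allows different depths at the two ends.

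\smallskip
Fronts between two depths have long been known in asymptotic models of \eqref{ns}; see Mei \cite{Mei}. For the full equations, the closest result known to us is that of Stevenson and Tice \cite{ST}, who gave the first construction of bores. They work in two dimensions, with thin layers and a slip condition at the bottom, and obtain the bores by justifying a shallow water limit. Theirs is an existence theorem. We know of no stability theorem for bores of the full equations, and of no construction with a no-slip bottom.

\smallskip
For viscous shocks, the method of anti-derivatives is due to Matsumura and Nishihara \cite{MN1} and Goodman \cite{Go}. Weights that grow away from the shock were used by Sattinger \cite{Sa} and by Kawashima and Matsumura \cite{KM}. A weight depending on the profile, which handles large amplitudes without convexity, was introduced in \cite{MN2}. Kreiss and Kreiss \cite{KK} deduced nonlinear stability from resolvent bounds with $L^1$ forcing. Recently Deng and Xu \cite{DX} studied planar Boltzmann shocks on $\R\times\T^2$. They separate the conserved quantities from a dissipated microscopic part, take the anti-derivative only of the transversal average of the former, and treat the other modes by the Poincar\'e inequality.

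\subsection{Goal and idea of the proof}
We show that for all $h_->h_+>0$ and all small slopes, \eqref{ns} has a planar bore, which is asymptotically stable under 3-D perturbations with non-zero mass.

\smallskip
The plan is that of \cite{DX}, carried over to a free boundary. The depth is the only conserved quantity and acts as the macroscopic variable. The velocity is damped by friction at the bottom and acts as the microscopic one. An energy estimate controls the velocity and the gradient of the surface, and hence all non-zero transversal modes. It leaves out only the $L^2$ norm of the averaged depth perturbation.

\smallskip
To recover that norm, we test the momentum equation with a parabolic velocity profile whose amplitude is a weighted anti-derivative of the averaged depth. The pressure drops out. What remains is a scalar convection-diffusion equation for the anti-derivative, up to a remainder that the first estimate shows to be small. The smallness comes from the slope and not from the amplitude, which is why $h_-/h_+$ is unrestricted. We prove both estimates for the resolvent, uniformly in the time frequency. Frequency zero then gives the existence of the bore, and integration over all frequencies gives its stability.

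\smallskip
Section \ref{S2} contains the ansatz and the main theorem. Section \ref{S3} reduces the theorem to three estimates, which are proved in Section \ref{S4}.

\section{Ansatz and main result}\label{S2}
We first transfer \eqref{ns} to a fixed slab. We then build an approximate bore from the lubrication equation and state the theorem.

\subsection{Notations}
Fix $h_->h_+>0$, $\sigma>0$ and $L>0$. The constants $C,c>0$ depend only on these numbers, and $\e$ is small in terms of them. Let $\Omega:=\Sigma\times(0,1)$, with coordinates $(x,y,z)$, and give $\T$ total measure one. The subscript $\parallel$ marks the first two components of a vector. We put
\[
\Delta:=\p_x^2+\p_y^2,\qquad\Lambda:=(1-\Delta)^{1/2},\qquad
\|\cdot\|:=\|\cdot\|_{L^2(\Omega)},\qquad|\cdot|_r:=\|\cdot\|_{H^r(\Sigma)}.
\]
The \emph{zero mode} of $f$ is $\mr f:=\int_\T f\,dy$.

A field $v\in H^1_{\rm loc}(\overline\Omega)$ is \emph{admissible} if $\dv v=0$ and $v|_{z=0}=0$. We write $\mc V$ for the space of admissible fields in $H^1(\Omega)$. For admissible $v$,
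\begin{align}\label{trace}
\Gamma v:=v_3|_{z=1}=-\dv\int_0^1v_\parallel\,dz.
\end{align}

\subsection{Flattening of the domain}
Put $x=x_1-st$, $y=x_2$ and $D:=\p_t-s\p_x$, and define $z$ by
\[
x_3=\theta:=\mc Eh,\qquad \mc Eh:=z\,e^{(1-z)^2\Delta}h,\qquad J:=\theta_z.
\]
We shall always have $J\ge h_+/2$. In these coordinates the gradient is
$\nabla^\theta=(\nabla_\parallel-J^{-1}\nabla_\parallel\theta\,\p_z,\ J^{-1}\p_z)$, and we denote the symmetric gradient by $\DD^\theta$. As in \cite{Be}, write
\[
u=M\sv,\qquad M\sv:=\big(J^{-1}\sv_\parallel,\ \sv_3+J^{-1}\sv_\parallel\cdot\nabla_\parallel\theta\big).
\]
Then $J\nabla^\theta\cdot u=\dv\sv$ and $Ju\cdot\nabla^\theta=\sv\cdot\nabla$, and $u\cdot N=\Gamma\sv$ on the surface. In particular $\sv$ is admissible. We test the momentum equation with $M\varphi$, where $\varphi$ is admissible and has compact support. This turns \eqref{ns} into
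\begin{align}\label{sys}
\mc F(\sv,h)=0,\qquad Dh=\Gamma\sv,
\end{align}
where
\begin{align}\label{F}
\mc F(\sv,h)[\varphi]:={}&\int_\Omega\Big\{\big(JD-(D\theta)\p_z+\sv\cdot\nabla\big)(M\sv)\cdot M\varphi
+2J\,\DD^\theta(M\sv):\DD^\theta(M\varphi)-\e\varphi_1\Big\}\notag\\
&+\int_\Sigma\big(h-\sigma\mc H(h)\big)\Gamma\varphi .
\end{align}
For smooth functions \eqref{sys} is equivalent to \eqref{ns}, the pressure being the Lagrange multiplier of the constraint $\dv\varphi=0$. By a \emph{solution} we mean a solution of this variational form, in the sense of distributions in $t$. Note that \eqref{sys} is invariant under translations in $(x,y)$.

The following fields connect the velocity with the depth. Let $\chi(z):=z-z^2/2$, and for a function $\Psi(x)$ put
\begin{align}\label{Pi}
\Pi\Psi:=\Big(\chi\Psi,\ 0,\ -\Psi_x\int_0^z\chi\Big).
\end{align}
This field is admissible, and $\Gamma\Pi\Psi=-\Psi_x/3$. Since $\chi''=-1$ and $\chi'(1)=0$,
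\begin{align}\label{chi}
\int_0^1\chi'\,\p_zv_1\,dz=\int_0^1v_1\,dz\qquad\text{for admissible }v.
\end{align}

\subsection{Construction of the ansatz}
Define
\begin{align}\label{QG}
\begin{aligned}
Q(H)&:=\bar cH-\tfrac13h_-h_+(h_-+h_+),\\
G(H)&:=1-\frac{3Q(H)}{H^3}=\frac{(H-h_-)(H-h_+)(H+h_-+h_+)}{H^3}.
\end{aligned}
\end{align}
Let $H(S)$ solve $H'=G(H)$ with $H(0)=(h_-+h_+)/2$. This is the front of speed $\bar c$ for the lubrication flux $\frac13H^3(1-H')$. It decreases strictly from $h_-$ to $h_+$. The zeros $h_\pm$ of $G$ are simple and $H''=G_H(H)H'$, so
\begin{align}\label{Hprop}
|H'(S)|\le Ce^{-c|S|},\qquad |H^{(n)}|\le C_n|H'|\quad(n\ge1),\qquad |H'(S+S_1)|\le e^{C|S_1|}|H'(S)|.
\end{align}
From now on $H$, $H'$ and $Q=Q(H)$ are evaluated at $S=\e x$. Our ansatz is
\begin{align}\label{ansatz}
h^a:=H,\qquad \sv^a:=3\e\,\Pi Q .
\end{align}
It satisfies $Dh^a=\Gamma\sv^a$ exactly. Since $Q(h_\pm)=h_\pm^3/3$, it tends to the flows \eqref{nusselt} as $x\to\pm\infty$.

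We write $\mc O(\e^n)$ for a smooth function of $(x,z)$ that is bounded, together with each of its derivatives, by a constant times $\e^n|H'|$. By \eqref{Hprop},
\begin{align}\label{thetaa}
\theta^a:=\mc Eh^a=zH+z\int_0^{(1-z)^2}e^{r\Delta}\p_x^2h^a\,dr=zH+\mc O(\e^2).
\end{align}

\subsection{Main theorem}
We treat an unweighted and an exponentially weighted setting together:
\[
\text{(U)}\quad W=1,\ \ \mu=0;\qquad\qquad
\text{(E)}\quad W=\cosh(\beta\e x),\ \ \mu=c_*\e^2.
\]
The constants $\beta,c_*\in(0,1)$ are fixed in Lemmas \ref{weight} and \ref{anti}. For $\la\in\mathbb C$ and $U=(v,\eta)$ with $v$ admissible, set
\begin{align}\label{Xnorm}
\|v\|_\la:=\|v\|_{H^1}+|\la|^{1/2}\|v\|,\qquad
\|U\|_{X_\la}:=\|\Lambda^2(Wv)\|_\la+|W\eta|_{7/2}+|\la|\,|W\eta|_{5/2}.
\end{align}
Let $X$ be the space of such pairs with $\|U\|_{X_0}<\infty$. Let $\XX$ be the space of $X$-valued functions that vanish for $t<-1$ and satisfy
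\begin{align}\label{XX}
\begin{aligned}
e^{\mu t}\Lambda^2(Wv)&\in H^{3/8}(\R;H^1(\Omega))\cap H^{7/8}(\R;L^2(\Omega)),\\
e^{\mu t}W\eta&\in H^{3/8}(\R;H^{7/2}(\Sigma))\cap H^{11/8}(\R;H^{5/2}(\Sigma)),
\end{aligned}
\end{align}
with the corresponding norm. The exponent $3/8$ is above $1/4$, which makes $v$ bounded and continuous. It is below $1/2$, so the initial stress need not satisfy a compatibility condition. Finally, fix $\zeta\in C_c^\infty(-1,1)$ with $\zeta(0)=1$.

\begin{Thm}\label{mt}
Let $h_->h_+>0$, $\sigma>0$ and $L>0$. There are positive constants $\e_0,\delta_0,\delta_1,C$ such that the following holds for $0<\e\le\e_0$.

\smallskip
\noindent{\rm(i) Existence.} System \eqref{sys} has a time-independent solution $(\sv_b,h_b)=(\sv^a,h^a)+U_*$ with $\|U_*\|_{X_0}\le C\e^{3/2}$ in the setting {\rm(E)}. It does not depend on $y$, the second component of $\sv_b$ vanishes, and
\[
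|h_b(x)-H(\e x)|\le C\e^{3/2}e^{-\beta\e|x|}.
\]
It is the only time-independent solution $(\sv^a,h^a)+(v,\eta)$ with $\|(v,\eta)\|_{X_0}\le\delta_0\e^{1/2}$ in {\rm(E)} and $\int_\Sigma\eta=0$.

\smallskip
\noindent{\rm(ii) Stability.} Consider initial data $(\sv_0,h_0)$ with $\sv_0$ admissible and $\mr h_0-h_b\in L^1(\R)$. Put
\begin{gather*}
x_0:=\frac1{h_--h_+}\int_\R(\mr h_0-h_b)\,dx,\\
U_0=(v_0,\eta_0):=(\sv_0,h_0)(\cdot+x_0)-(\sv_b,h_b),\qquad \Phi_0(x):=\int_{-\infty}^x\mr\eta_0 .
\end{gather*}
In either setting {\rm(U)} or {\rm(E)}, suppose that
\begin{align}\label{small}
\mc I:=\|U_0\|_{X_0}+|W\Phi_0|_0\le\delta_1\e^{1/2}.
\end{align}
Then \eqref{sys} has a global solution with these data, of the form
\[
(\sv,h)(t,\cdot+x_0)=(\sv_b,h_b)+U(t),
\]
where $U=(v,\eta)$, continued by $\zeta(t)U_0$ for $t<0$, belongs to $\XX$. The solution is unique in this class, and $\|U\|_\XX\le C\mc I$. The quantity
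\begin{align}\label{asympt}
e^{\mu t}\big(\|Wv(t)\|_{L^2\cap L^\infty(\Omega)}+|W\eta(t)|_3\big)
\end{align}
is at most $C\mc I$ for all $t\ge0$, and tends to zero as $t\to\infty$.
\end{Thm}

\begin{Rem}
No zero-mass condition is imposed. For fixed $\e$, condition \eqref{small} holds in (U) whenever $\langle x\rangle(\sv_0-\sv_b,h_0-h_b)$ is small enough in the norm of $X_0$. Indeed, $x_0$ is then small. So is $\langle x\rangle U_0$, by (i) and the continuity of translations. The choice of $x_0$ gives $\int\mr\eta_0=0$, and Hardy's inequality yields $|\Phi_0|_0\le2|x\mr\eta_0|_0$.
\end{Rem}

\begin{Rem}
The theorem assumes no spectral condition and no bound on $h_-/h_+$. It does need $\sigma>0$, and $\e_0$ depends on $h_\pm$, $\sigma$ and $L$. The bores of \cite{ST} belong to a different regime, and we make no claim about their stability.
\end{Rem}

\section{Preliminaries and formulation of problem}\label{S3}
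After two auxiliary lemmas, we write the equation for the perturbation, state the estimates that we need, and deduce Theorem \ref{mt} from them.

\subsection{Useful lemmas}
\begin{Lem}\label{ext}
{\rm(1)} For $n=0,1,2$ we have $\|W\mc E\eta\|_{H^n}\le C|W\eta|_{n-1/2}$. If $\eta$ does not depend on $y$ and $n=1,2$, then $\p_z^n(\mc E\eta-z\eta)=\p_xg_n$ with $\|Wg_n\|\le C|W\eta|_{1/2}$.

{\rm(2)} There is a linear map $\mc B:H^{3/2}(\Sigma)\to\mc V$ such that
\[
\Gamma\mc B\eta=-\Delta\Lambda^{-1}\eta,\qquad\|\mc B\eta\|\le C|\eta|_{1/2},\qquad\|\mc B\eta\|_{H^1}\le C|\nabla\eta|_{1/2}.
\]

{\rm(3)} If $f\in H^1(\Omega)^3$ vanishes at $z=0$, then $\|f\|_{H^1}\le C\|\DD f\|$.
\end{Lem}
\begin{proof}
Let $\xi$ be dual to $(x,y)$. The symbol of $\p_z^n\mc E$ has $L^2(0,1)$ norm $O(\langle\xi\rangle^{n-1/2})$. The symbol $(i\xi_1)^{-1}\p_z^n[z(e^{-(1-z)^2\xi_1^2}-1)]$ is entire and has norm $O(\langle\xi\rangle^{1/2})$. Both bounds persist when $\xi_1$ is replaced by $\xi_1\pm i\beta\e$. In (E), a Sobolev norm of $Wf$ is equivalent to the sum of those of $e^{\pm\beta\e x}f$. So (1) follows from Plancherel's theorem.

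For (2), take $\mc B\eta=(\nabla_\parallel\Xi_z,-\Delta\Xi)$ with $\Xi=z^2e^{(z-1)\Lambda}\Lambda^{-1}\eta$, and use Plancherel's theorem again. Part (3) is Korn's inequality on the boxes $(n,n+1)\times(0,L)\times(0,1)$, summed over $n$.
\end{proof}

Next we choose the weights for the anti-derivative. Following \cite{MN2}, let
\begin{align}\label{wB}
w:=\frac{H^3}{H+h_-+h_+},\qquad\text{so that}\qquad B:=(wG)_H=2H-h_--h_+ .
\end{align}
Let $\varsigma$ be smooth, odd and nondecreasing, with $\varsigma(S)=1$ for $S\ge1$. Put
\[
\omega(S):=1+\beta\int_0^S\varsigma\rho,\qquad
\rho(S):=\begin{cases}\cosh^{-2}(\beta(S-S_0))&\text{in (U)},\\ \cosh^2(\beta S)&\text{in (E)},\end{cases}
\]
where $S_0\in\R$ is a free parameter.

\begin{Lem}\label{weight}
One can fix $\beta>0$ so that, uniformly in $S_0$,
\[
-(B\omega+w\omega')'\ge c\,(|H'|\omega+\rho),\qquad |\omega'|+|\omega''|\le C\rho\le C\omega,\qquad cW^2\le\omega(\e x)\le CW^2,
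\]
and $\cosh(\beta S)|H'(S)|\le Ce^{-c|S|}$.
\end{Lem}
\begin{proof}
We have $|\rho'|\le2\beta\rho$ and $\rho(0)\le1$. Hence $\rho\le C\omega$, with $C$ independent of $\beta$. Since $B$ and $\omega'$ have opposite signs,
\[
-(B\omega+w\omega')'=2|H'|\omega+|B||\omega'|-w_HH'\omega'-w\omega''.
\]
The third term on the right is at most $C\beta|H'|\omega$ in modulus. For $|S|\ge1$ we have $|B||\omega'|\ge c\beta\rho$ and $|\omega''|\le2\beta^2\rho$. For $|S|\le1$ we have $|H'|\ge c$, $\rho\le C$ and $|\omega''|\le C\beta$. This proves the first inequality for small $\beta$. The others follow from the definitions and \eqref{Hprop}.
\end{proof}

\subsection{Formulation of problem}
Expand $\mc F$ about the ansatz:
\[
\mc F\big((\sv^a,h^a)+U\big)=\mc F^a+\mc LU+\mc N(U),
\]
where $\mc F^a:=\mc F(\sv^a,h^a)$, the operator $\mc L$ is linear and $\mc N$ is at least quadratic. Then \eqref{sys} reads
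\begin{align}\label{pert}
\LL U:=(\mc LU,\ D\eta-\Gamma v)=-(\mc F^a+\mc N(U),\ 0).
\end{align}
The coefficients of $\LL$ depend only on $(x,z)$. Replacing $\p_t$ by $\la$ gives operators $\mc L_\la$ and $\LL_\la$. For complex fields, all functionals are taken antilinear in $\varphi$.

For a functional $\ell$ on compactly supported admissible fields, and for $\dd=(\ell,j)$, put
\[
\|\ell\|_{Y_\la}:=\sup_\varphi\frac{|\ell[\varphi]|}{\|\Lambda^{-2}(W^{-1}\varphi)\|_\la},\qquad
\|\dd\|_{Y_\la}:=\|\ell\|_{Y_\la}+|Wj|_{5/2}.
\]
Let $Y$ be the space of those $\dd$ with $\|\dd\|_{Y_0}<\infty$. For a function $g(x)$, the field
\begin{align}\label{Pg}
P_g\varphi:=\Big(g\varphi_\parallel,\ g\varphi_3-g_x\int_0^z\varphi_1\Big)
\end{align}
is admissible whenever $\varphi$ is. Taking cutoffs for $g$, we see that $\ell$ extends by density to all admissible $\varphi$ with $W^{-1}\varphi\in H^1$. The action of $\ell$ on long waves is measured by
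\begin{align}\label{semi}
[\ell]:=\sup_{W^{-1}\Psi\in H^2(\R)}\frac{|\ell[\Pi\Psi]|}{\e^{1/2}\|W^{-1}\Psi\|_{L^\infty}+|W^{-1}(\Psi_x,\Psi_{xx})|_0}.
\end{align}

A hat denotes the Laplace transform in $t$. Multiplication by $e^{-rt}$, $0\le r\le2$, is uniformly bounded on Sobolev functions supported in $t\ge-1$. Hence Plancherel's theorem gives
\begin{align}\label{laplace}
\|U\|_\XX^2\simeq\sup_{-\mu<\varrho<1}\int_{\re\la=\varrho}\langle\la\rangle^{3/4}\|\hat U(\la)\|_{X_\la}^2\,|d\la| .
\end{align}
For time-dependent functionals we set
\[
\|\ell\|_\YY^2:=\sup_{-\mu<\varrho<1}\int_{\re\la=\varrho}\Big(\langle\la\rangle^{3/4}\|\hat\ell(\la)\|_{Y_\la}^2+\mathbf 1_{|\la|\le1}[\hat\ell(\la)]^2\Big)|d\la| .
\]

\subsection{The decomposition for zero and non-zero modes}
The non-zero modes obey the Poincar\'e inequality $|f-\mr f|_r\le C|f_y|_r$. Splitting the zero mode into high and low frequencies, we obtain
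\begin{align}\label{poincare}
|f|_{7/2}\le C\big(|\nabla f|_{5/2}+|\mr f|_0\big).
\end{align}
Anti-derivatives are taken of zero modes only. Define
\[
X^\flat:=\{(v,\eta)\in X:\ \mr\eta=\Phi_x,\ W\Phi\in L^2\},\qquad
Y^\flat:=\{(\ell,j)\in Y:\ \mr j=K_x,\ WK\in L^2\}.
\]
Their norms are those of $X_0$ and $Y_0$, increased by $|W\Phi|_0$ and $|WK|_0$ respectively. In (E), Young's inequality shows that $X^\flat=\{U\in X:\int_\Sigma\eta=0\}$. By \eqref{trace}, $\LL_\la$ maps $X^\flat$ into $Y^\flat$, with
\begin{align}\label{mass}
K=\la\Phi-s\Phi_x+q,\qquad q:=\int_0^1\mr v_1\,dz.
\end{align}

\subsection{The linear and nonlinear estimates}
\begin{Prop}\label{lin}
{\rm(a)} In {\rm(E)}, if $\|\ell\|_{Y_0}<\infty$, then $\LL_0U=(\ell,0)$ has a unique solution in $X^\flat$, and $\|U\|_{X_0}\le C(\|\ell\|_{Y_0}+[\ell])$.

{\rm(b)} In {\rm(U)} or {\rm(E)}, let $\ell$ vanish for $t<0$ with $\|\ell\|_\YY<\infty$, and let $\dd_0\in C^1([0,1];Y^\flat)$. Then the equation $\LL V=(\ell,0)+\mathbf 1_{[0,1]}(t)\dd_0$ has a solution $V\in\XX$ that vanishes for $t<0$, and
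\[
\|V\|_\XX\le C\big(\|\ell\|_\YY+\|\dd_0\|_{C^1([0,1];Y^\flat)}\big).
\]

{\rm(c)} If $V\in\XX$ and $\LL V=0$ for $t<T$, then $V=0$ for $t<T$.
\end{Prop}

\begin{Prop}\label{res}
In {\rm(E)} we have $\|\mc F^a\|_{Y_0}+[\mc F^a]\le C\e^{3/2}$.
\end{Prop}

\begin{Prop}\label{nonlin}
There is $r_0>0$, independent of $\e$, with the following property. Let $U_1,U_2\in X$ and $V_1,V_2\in\XX$ have norms at most $r\le r_0$. Then
\begin{gather}
\|\mc N(U_1)-\mc N(U_2)\|_{Y_0}+[\mc N(U_1)-\mc N(U_2)]\le C\e^{-1/2}r\|U_1-U_2\|_{X_0},\label{N1}\\
\|\mc N(U_1+V_1)-\mc N(U_1+V_2)\|_\YY\le C\e^{-1/2}r\|V_1-V_2\|_\XX,\label{N2}\\
\|\mc N(U_1+\zeta U_2)-\mc N(U_1)\|_{C^1([0,1];Y_0)}\le C\|U_2\|_{X_0}.\label{N3}
\end{gather}
Moreover, for $(v,\eta)\in\XX$ the quantity \eqref{asympt} is at most $C\|(v,\eta)\|_\XX$ and tends to zero as $t\to\infty$.
\end{Prop}

\subsection{Proof of Theorem \ref{mt}}
Put $r=\delta_0\e^{1/2}$, with $\delta_0$ small. All maps below preserve real-valued functions.

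\smallskip
(i) By Proposition \ref{lin}(a) and \eqref{N1}, the map $U\mapsto-\LL_0^{-1}(\mc F^a+\mc N(U),0)$ has Lipschitz constant $C\delta_0\le1/2$ on the ball of radius $r$ in $X$. By Proposition \ref{res}, the image of $0$ has norm at most $C\e^{3/2}\le r/2$. So the map has a unique fixed point $U_*$ in the ball, and $\|U_*\|_{X_0}\le C\e^{3/2}$. Its fixed points are exactly the steady solutions of \eqref{pert} in the ball with $\int\eta=0$. The problem is invariant under translations and reflection in $y$. By uniqueness $U_*$ is invariant too, so it is independent of $y$ and $v_{*2}=0$. The pointwise bound follows from Sobolev's inequality.

\smallskip
(ii) After a translation we may assume $x_0=0$. We seek a solution of \eqref{pert} on $t>0$ of the form $U_*+\zeta U_0+V$, where $V\in\XX$ vanishes for $t<0$. Such a $V$ is continuous in time, so $V(0)=0$. Put
\[
\dd_0:=-\LL(\zeta U_0)-\big(\mc N(U_*+\zeta U_0)-\mc N(U_*),\,0\big).
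\]
By \eqref{mass} and \eqref{N3}, its norm in $C^1([0,1];Y^\flat)$ is at most $C\mc I$. Let $\mc T(V)$ be the solution, given by Proposition \ref{lin}(b), of
\[
\LL\,\mc T(V)=\mathbf 1_{[0,1]}\dd_0-\big(\mc N(U_*+\zeta U_0+V)-\mc N(U_*+\zeta U_0),\,0\big).
\]
Take $\delta_1$ much smaller than $\delta_0$. By \eqref{N2}, $\mc T$ has Lipschitz constant at most $1/2$ on the ball $\|V\|_\XX\le r$, and $\|\mc T(0)\|_\XX\le C\mc I\le r/4$. Its fixed point $V$ gives the solution $U=\zeta U_0+V$, with $\|V\|_\XX\le r/2$ and $\|U\|_\XX\le C\mc I$. The assertions about \eqref{asympt} follow from Proposition \ref{nonlin}.

For uniqueness, let $V+Z$ give another solution. Suppose $Z\ne0$, and let $T_0\ge0$ be the largest time such that $Z=0$ for $t<T_0$. Translations are continuous in $\XX$. So for small $T>0$ the function $V^0:=V+Z-Z(\cdot-T)$ lies in the ball. It equals $V+Z$ for $t<T_0+T$. Since $\mc N$ is local in time, Proposition \ref{lin}(c) shows inductively that every iterate $\mc T^n(V^0)$ equals $V+Z$ for $t<T_0+T$. These iterates converge to $V$, which contradicts the choice of $T_0$. \qed

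\section{The a priori estimate}\label{S4}
It remains to prove Propositions \ref{lin}--\ref{nonlin}. Most of the work concerns the first.

\subsection{Strategy of proof}
In the next three lemmas $U=(v,\eta)\in X$ and $\dd=(\ell,j):=\LL_\la U$. The size of the microscopic part is
\[
\mc M:=\|Wv\|_{H^1}+|W\nabla\eta|_0+\e\|U\|_{X_\la}.
\]
The first lemma shows that $\mc M$ is small compared with $U$, and that only the zero mode of $\eta$ is left to estimate.

\begin{Lem}\label{micro}
If $\re\la\ge-\e$, then
\begin{align}\label{m1}
\mc M^2\le C\big(\|\dd\|_{Y_\la}+\e\|U\|_{X_\la}\big)\|U\|_{X_\la},\qquad
\|U\|_{X_\la}\le C\big(\|\dd\|_{Y_\la}+|W\mr\eta|_0\big).
\end{align}
If in addition $|\la|\ge1$, then
\begin{align}\label{high}
\|U\|_{X_\la}\le C\|\dd\|_{Y_\la}.
\end{align}
The operator $\LL_1:X\to Y$ is bijective.
\end{Lem}

The second lemma expresses the flux $q$ of \eqref{mass} in terms of the depth.

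\begin{Lem}\label{flux}
If $W^{-1}\Psi\in H^2(\R)$, then
\[
\ell[\Pi\Psi]=\int_\R\Big(\frac q{H^3}-\frac{3\e Q}{H^4}\mr\eta+\frac13\mr\eta_x\Big)\overline\Psi\,dx+\mc R,
\]
where
\begin{align}\label{Rbound}
|\mc R|\le C\mc M\,\big|W^{-1}(\Psi_x,\ \Psi_{xx},\ \e H'\Psi,\ \la\Psi,\ \la\Psi_x)\big|_0.
\end{align}
\end{Lem}

The third is the estimate for the anti-derivative. For $U\in X^\flat$ put
\begin{align}\label{GS}
\Psi:=w\omega\Phi,\qquad \mc G^2:=\e^2\int_\R(|H'|\omega+\rho)|\Phi|^2dx,\qquad
\mc S:=3\int_\R\frac{K\overline\Psi}{H^3}\,dx-3\ell[\Pi\Psi],
\end{align}
where $\omega$ and $\rho$ are evaluated at $\e x$.

\begin{Lem}\label{anti}
One can fix $c_*>0$ so that, for $U\in X^\flat$ and $\re\la>-\mu$,
\begin{align}\label{key}
c\Big(\|U\|_{X_\la}^2+\mc G^2+(\re\la+\mu)|W\Phi|_0^2\Big)\le C\big(\|\dd\|_{Y_\la}^2+|WK|_0^2\big)+\re\mc S.
\end{align}
\end{Lem}

The proofs use the following description of $\mc L_\la$. Apart from $-\e\varphi_1$, the volume integrand in \eqref{F} vanishes when $\sv=0$. So each term of its linearization that contains $\mc E\eta$ also contains $\sv^a$ or $\nabla\sv^a$, and hence a factor $\e$. The volume part of $\mc L_\la U[\varphi]$ is therefore a finite sum of terms
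\begin{align}\label{terms}
\int_\Omega k\,f\,\overline\phi\qquad\text{and}\qquad\la\int_\Omega k\,f_0\,\overline{\varphi_i}.
\end{align}
Here $\phi$ is a component of $(\varphi,\nabla\varphi)$, $f$ is a component of $(v,\nabla v,\e\nabla\mc E\eta,\e\nabla^2\mc E\eta)$, and $f_0$ is a component of $(v,\e\mc E\eta,\e\nabla\mc E\eta)$. The coefficients $k(x,z)$ are bounded with all their derivatives, and $k_x=\mc O(\e)$. By Lemma \ref{ext},
\begin{align}\label{fM}
\|Wf\|+\|Wf_0\|\le C\mc M.
\end{align}
The surface part is
\begin{align}\label{surf}
\int_\Sigma\big(\eta-\sigma\dv(A\nabla\eta)\big)\overline{\Gamma\varphi},\qquad A=I+\mc O(\e^2).
\end{align}
In particular $\|\dd\|_{Y_\la}\le C\|U\|_{X_\la}$.

\subsection{Estimate on the microscopic part}
\begin{proof}[Proof of Lemma \ref{micro}]
\emph{Step 1: the principal part.} In the coefficients of $\LL_\la$, replace $s$, $\sv^a$, $\nabla\sv^a$ and $\nabla^2\theta^a$ by zero, $\nabla\theta^a$ by $He_3$, and $A$ by $I$. The coefficients and their derivatives change by $O(\e)$. By \eqref{terms}, \eqref{surf} and Lemma \ref{ext}, the operator changes by $O(\e)$ in norm from $X_\la$ to $Y_\la$, uniformly in $\la$. The result is
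\[
\LL^0_\la U:=\big(\la m(v,\cdot)+a(v,\cdot)+b(\eta,\Gamma\,\cdot),\ \la\eta-\Gamma v\big),
\]
where $m,a,b$ are the Hermitian forms with
\begin{gather*}
m(v,v)=\int_\Omega H^{-1}|v_\parallel|^2+H|v_3|^2,\qquad b(\eta,\eta)=\int_\Sigma|\eta|^2+\sigma|\nabla\eta|^2,\\
a(v,v)=\int_\Omega\frac2H\big(|\DD_\parallel v_\parallel|^2+|\p_zv_3|^2\big)+H\big|H^{-2}\p_zv_\parallel+\nabla_\parallel v_3\big|^2.
\end{gather*}
The form $b$ is also used as a pairing of $H^{3/2}$ with $H^{1/2}$. Korn's inequality for the field $(H^{-2}v_\parallel,v_3)$ gives $\|v\|_{H^1}^2\le Ca(v,v)+C\e^2\|v\|^2$. So $a$ is coercive on $\mc V$.

\smallskip
\emph{Step 2: removal of $W$ and $\Lambda^2$.} The operators \eqref{Pg} satisfy $P_WP_{1/W}=I$. Also $P_{W^{\pm1}}=(I+\e R_\pm)W^{\pm1}$, where $R_+$ and $R_-$ are uniformly bounded for each of the norms $\|\Lambda^{2}\cdot\|_{H^n}$ and $\|\Lambda^{-2}\cdot\|_{H^n}$, $n=0,1$. Hence the substitutions
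\[
\tilde v=\Lambda^2P_Wv,\qquad\tilde\eta=\Lambda^2(W\eta),\qquad\tilde\varphi=\Lambda^{-2}P_{1/W}\varphi,\qquad\tilde j=\Lambda^2(Wj)
\]
identify $X$ with $\mc V\times H^{3/2}$ and $Y$ with $\mc V^*\times H^{1/2}$. Uniformly in $\e$ and $\la$,
\[
\|U\|_{X_\la}\simeq\|\tilde v\|_\la+|\tilde\eta|_{3/2}+|\la||\tilde\eta|_{1/2},
\]
and the norm of a functional is equivalent to the dual norm of $\|\tilde\varphi\|_\la$.

The forms $m,a,b$ are local. Every derivative that falls on $W$ or on $H$ yields a factor $\e$. In particular $\Lambda^2k(H)\Lambda^{-2}-k(H)$ is $O(\e)$ on $L^2$ for smooth $k$. So in the new variables $\LL_\la$ is again $\LL^0_\la+O(\e)$. That is,
\begin{align}\label{model}
\la m(\tilde v,\tilde\varphi)+a(\tilde v,\tilde\varphi)+b(\tilde\eta,\Gamma\tilde\varphi)=\ell_1[\tilde\varphi]\quad(\tilde\varphi\in\mc V),\qquad\la\tilde\eta-\Gamma\tilde v=j_1,
\end{align}
where $(\ell_1,j_1)$ has norm at most $C(\|\dd\|_{Y_\la}+\e\|U\|_{X_\la})$.

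\smallskip
\emph{Step 3: the energy estimate.} Put $\mc D:=(\|\dd\|_{Y_\la}+\e\|U\|_{X_\la})\|U\|_{X_\la}$. The choice $\tilde\varphi=\tilde v$ gives
\[
\la m(\tilde v,\tilde v)+a(\tilde v,\tilde v)+\bar\la\,b(\tilde\eta,\tilde\eta)=\ell_1[\tilde v]+b(\tilde\eta,j_1).
\]
Taking real parts, we get $\|\tilde v\|_{H^1}^2\le C\mc D$. Since $|j_1|_{1/2}^2\le C\mc D$, the second equation of \eqref{model} then gives $|\la|^2|\tilde\eta|_{1/2}^2\le C\mc D$.

Next choose $\tilde\varphi=\mc B\tilde\eta$. By Lemma \ref{ext}(2), $\|\tilde\varphi\|_\la\le C\|U\|_{X_\la}$ and $b(\tilde\eta,\Gamma\tilde\varphi)\ge c|\nabla\tilde\eta|_{1/2}^2$. Hence
\[
|\nabla\tilde\eta|_{1/2}^2\le C\big(\mc D+\|\tilde v\|\,|\la||\tilde\eta|_{1/2}+\|\tilde v\|_{H^1}|\nabla\tilde\eta|_{1/2}\big),
\]
so $|\nabla\tilde\eta|_{1/2}^2\le C\mc D$. By \eqref{trace}, $|b(\tilde\eta,\Gamma\tilde v)|\le C|\nabla\tilde\eta|_{1/2}\|\tilde v\|_{H^1}$. Using $\tilde\varphi=\tilde v$ once more, we get $|\la|\|\tilde v\|^2\le C\mc D$. Altogether
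\begin{align}\label{dissip}
\|\tilde v\|_\la^2+|\nabla\tilde\eta|_{1/2}^2+|\la|^2|\tilde\eta|_{1/2}^2\le C\mc D.
\end{align}
This implies the bound for $\mc M$. With \eqref{poincare} it gives $\|U\|_{X_\la}^2\le C(\mc D+|W\mr\eta|_0^2)$, and hence the second bound in \eqref{m1}. If $|\la|\ge1$, the left side of \eqref{dissip} controls $\|U\|_{X_\la}^2$, which proves \eqref{high}.

\smallskip
\emph{Step 4: solvability at $\la=1$.} The computation of Step 3 shows that $\LL^0_1:\mc V\times H^{3/2}\to\mc V^*\times H^{1/2}$ is bounded below, uniformly in $\e$. We check that its range is dense. Let $\ell_1\in\mc V^*$ and $j_1\in H^1$. On $\mc V_1:=\{v\in\mc V:\Gamma v\in H^1\}$, the Lax--Milgram theorem solves
\[
(m+a)(v,\varphi)+b(\Gamma v+j_1,\Gamma\varphi)=\ell_1[\varphi]\qquad(\varphi\in\mc V_1).
\]
Put $\eta=\Gamma v+j_1\in H^1$. Testing with $\mc Bg$ for $g\in H^2$ gives $|b(\eta,\Delta\Lambda^{-1}g)|\le\text{const}\cdot|g|_{3/2}$, so $\eta\in H^{3/2}$. Mollification in $(x,y)$ shows that $\mc V_1$ is dense in $\mc V$. Thus $\LL^0_1(v,\eta)=(\ell_1,j_1)$. It follows that $\LL^0_1$ has a uniformly bounded inverse, and its $O(\e)$ perturbation $\LL_1$ is invertible.
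\end{proof}

\subsection{The law for the flux}
\begin{proof}[Proof of Lemma \ref{flux}]
Neither the coefficients nor $\varphi=\Pi\Psi$ depend on $y$, so we may replace $U$ by its zero mode. By \eqref{fM}, the following terms of \eqref{terms} obey \eqref{Rbound}.
\begin{enumerate}
\item Terms with a factor $\la$.
\item Terms in which $\phi$ is neither $\varphi_1$ nor $\p_z\varphi_1$. Such a $\phi$ is zero or a bounded multiple of $\Psi_x$ or $\Psi_{xx}$.
\item Terms whose coefficient is $\mc O(\e)$. We may thus replace $\nabla\theta^a$ by $He_3$, and $\nabla^2\theta^a$, $\e^{-1}\p_x\sv^a$, $\e^{-1}\sv_3^a$, $\e^{-1}\p_z\sv^a_3$ by zero.
\item Remaining terms in which $f=\p_xg$ with $\|Wg\|\le C\mc M$. Here we integrate by parts and use $k_x=\mc O(\e)$. This applies to $\p_xv$, to $v_3=-\p_x\int_0^zv_1$, to $\p_zv_3=-\p_xv_1$, and to $\e\p_x\mc E\eta$ and $\e\p_x\nabla\mc E\eta$. By Lemma \ref{ext}(1), it also allows us to replace $\p_z\mc E\eta$ by $\eta$ and $\p_z^2\mc E\eta$ by zero.
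\end{enumerate}
What is left is the linearization of the volume integrand within the class of steady parallel flows. In this class $\theta=z(H+\eta)$, the fields $\sv$ and $\varphi$ have no third component, and all derivatives in $t,x,y$ are set to zero. The inertial term of \eqref{F} then vanishes. Since $\varphi_2=0$, the viscous term equals $(H+\eta)^{-3}\p_z\sv_1\,\chi'\overline\Psi$. By \eqref{chi}, its integral in $z$ is
\[
(H+\eta)^{-3}(\e Q+q)\overline\Psi,
\]
whose linear part is $(H^{-3}q-3\e QH^{-4}\eta)\overline\Psi$.

In \eqref{surf} we have $\Gamma\varphi=-\Psi_x/3$. The gravity term gives $\frac13\int\eta_x\overline\Psi$. The capillary term is at most $C|W\eta_x|_0|W^{-1}\Psi_{xx}|_0$, so it obeys \eqref{Rbound}.
\end{proof}

\subsection{Estimates for anti-derivatives}
\begin{proof}[Proof of Lemma \ref{anti}]
Insert $\mr\eta=\Phi_x$ and $q=K-\la\Phi+\e\bar c\,\Phi_x$ in Lemma \ref{flux}, and multiply by $-3$. Since $G_H=9QH^{-4}-3\bar cH^{-3}$, we find
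\begin{align}\label{antieq}
\int_\R\Big(\frac{3\la}{H^3}\Phi+\e G_H\Phi_x-\Phi_{xx}\Big)\overline\Psi\,dx=\mc S+3\mc R.
\end{align}
By \eqref{wB} and $H'=G$, we have $(w\omega)'+G_Hw\omega=B\omega+w\omega'$. After integration by parts, the real part of the left side of \eqref{antieq} is therefore
\[
\re\la\int_\R\frac{3w\omega}{H^3}|\Phi|^2+\int_\R w\omega|\mr\eta|^2-\frac{\e^2}2\int_\R(B\omega+w\omega')'|\Phi|^2.
\]
By Lemma \ref{weight}, the last two terms add up to at least $c(|W\mr\eta|_0^2+\mc G^2)$. In (E) we have $\mc G^2\ge\e^2|W\Phi|_0^2$. We fix $c_*$ so small that $\mu\int3H^{-3}w\omega|\Phi|^2\le\frac c2\mc G^2$. In both settings we obtain
\begin{align}\label{a1}
c\Big(|W\mr\eta|_0^2+\mc G^2+(\re\la+\mu)|W\Phi|_0^2\Big)\le\re\mc S+3|\mc R|.
\end{align}

To bound $\mc R$, note that $|\p_x^n(w\omega)|\le C\e(|H'|\omega+\rho)$ for $n=1,2$, and that $|H'|\omega+\rho\le CW^2$. Therefore
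\begin{align}\label{Psi}
|W^{-1}(\Psi_x,\Psi_{xx},\e H'\Psi)|_0\le C(\|U\|_{X_\la}+\mc G).
\end{align}
By \eqref{mass},
\[
|W^{-1}(\la\Psi,\la\Psi_x)|_0\le C|\la|\big(|W\Phi|_0+|W\mr\eta|_0\big)\le C\big(\|U\|_{X_\la}+|WK|_0\big).
\]
So for every $\kappa\in(0,1)$,
\[
|\mc R|\le\kappa\big(\|U\|_{X_\la}^2+\mc G^2+|WK|_0^2\big)+C\kappa^{-1}\mc M^2.
\]
In \eqref{a1} we now bound $\mc M^2$ from above and $|W\mr\eta|_0^2$ from below by \eqref{m1}. Choosing first $\kappa$ and then $\e$ small, and using Young's inequality for $\|\dd\|_{Y_\la}\|U\|_{X_\la}$, we arrive at \eqref{key}.
\end{proof}

\subsection{Solution of the linear problem}
\begin{proof}[Proof of Proposition \ref{lin}]
\emph{Step 1: the resolvent exists.} From \eqref{GS},
\[
|\mc S|\le C\|\dd\|_{Y^\flat}\|U\|_{X^\flat}.
\]
By \eqref{key}, $\LL_\la:X^\flat\to Y^\flat$ is therefore bounded below, locally uniformly in the half-plane $\re\la>-\mu$. It is invertible at $\la=1$ by Lemma \ref{micro}, because \eqref{mass} then defines $\Phi$. The set where it is invertible is thus nonempty, open and closed in the half-plane. So $\LL_\la^{-1}$ exists and is holomorphic for $\re\la>-\mu$.

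\smallskip
\emph{Step 2: a uniform bound when $j=0$.} Now $K=0$. Let $\mc G_*$ be $\mc G$ in (E), and the supremum of $\mc G$ over $S_0$ in (U). It is finite since $W\Phi\in L^2$. Sobolev's inequality on the intervals $|\e x-S_0|\le1$ gives
\[
\e\|W\Phi\|_{L^\infty}^2\le C\big(|W\mr\eta|_0^2+\mc G_*^2\big).
\]
By \eqref{semi} and \eqref{Psi}, it follows that $|\mc S|\le C[\ell](\|U\|_{X_\la}+\mc G_*)$ for every $S_0$. Taking the supremum over $S_0$ in \eqref{key}, we get
\begin{align}\label{low}
\|\LL_\la^{-1}(\ell,0)\|_{X_\la}\le C\big(\|\ell\|_{Y_\la}+[\ell]\big),\qquad\re\la>-\mu.
\end{align}
In (E) the value $\la=0$ is allowed, and this proves (a).

\smallskip
\emph{Step 3: time-dependent data.} Part (c) follows from \eqref{high} on $\re\la\ge1$ and the Paley--Wiener theorem. For (b), let $\dd$ be the right side of the equation and put $\hat V=\LL_\la^{-1}\hat\dd$. This function is holomorphic for $\re\la>-\mu$. By \eqref{high} it is the Laplace transform of a distribution $V$ supported in $t\ge0$. We estimate the two parts of $\dd$ separately. For $(\ell,0)$, the bound follows from \eqref{laplace}, using \eqref{high} for $|\la|\ge1$ and \eqref{low} for $|\la|\le1$.

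Now let $\dd=\mathbf 1_{[0,1]}\dd_0$, and let $\mc I_0$ be the $C^1$ norm of $\dd_0$. Then $\|\hat\dd(\la)\|_{Y^\flat}\le C\mc I_0\langle\la\rangle^{-1}$. Since $\langle\la\rangle^{3/4-2}$ is integrable on vertical lines, \eqref{high} bounds the part $|\la|\ge1$ of \eqref{laplace}. It suffices to bound the finite quantity
\[
\mc A^2:=\int_{\re\la=\varrho}\|\hat V\|_{X_\la}^2|d\la|
\]
uniformly in $\varrho\in(-\mu,1)$. We integrate \eqref{key} over this line, with $S_0=0$. The expression $\mc S$ is a sesquilinear pairing of $\hat\dd$ and $\hat V$ that does not otherwise depend on $\la$. As $\dd$ is supported in $[0,1]$, Plancherel's theorem gives
\[
\Big|\int_{\re\la=\varrho}\mc S\,|d\la|\Big|\le C\mc I_0\Big(\int_0^1\|V(t)\|_{X^\flat}^2dt\Big)^{1/2}.
\]
By \eqref{mass}, the anti-derivative belonging to $V$ is $\Phi(t)=\int_0^t(K+s\mr\eta-q)\,dt'$. So the right side is at most $C\mc I_0(\mc I_0+\mc A)$. We conclude that $\mc A^2\le C\mc I_0(\mc I_0+\mc A)$, and hence $\mc A\le C\mc I_0$.
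\end{proof}

\subsection{Error of the ansatz}
\begin{proof}[Proof of Proposition \ref{res}]
We claim that
\begin{align}\label{Fa}
\mc F^a[\varphi]=\int_\Omega\Big\{\mc O(\e^3)\cdot(\varphi,\nabla\varphi)+\mc O(\e^2)\cdot(\p_x\varphi_1,\varphi_3,\nabla\varphi_3)\Big\}+\int_\Sigma\mc O(\e^2)\,\Gamma\varphi.
\end{align}
Since $\sv^a=O(\e)$, \eqref{thetaa} allows us to take $\theta=zH$. Then $u^a:=M\sv^a$ has components $u_1^a=3\e QH^{-1}\chi$, $u^a_2=0$ and $u_3^a=\mc O(\e^2)$. The inertial term is $\mc O(\e^3)\cdot\varphi$, and $\mc H(h^a)=\mc O(\e^2)$.

The entries $11$ and $33$ of $\DD^\theta u^a$ are $\mc O(\e^2)$. The same entries of $\DD^\theta(M\varphi)$ are $H^{-1}\p_x\varphi_1$ and $H^{-1}\p_z\varphi_3$, up to $\mc O(\e)\cdot(\varphi_1,\p_z\varphi_1)$. Their products have the form \eqref{Fa}. The only other contribution comes from
\begin{align*}
2(\DD^\theta u^a)_{13}&=3\e QH^{-2}\chi'+\mc O(\e^3),\\
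2(\DD^\theta M\varphi)_{13}&=H^{-2}\p_z\varphi_1+\big(\p_x+\mc O(\e)\p_z\big)\big(\varphi_3+\mc O(\e)\varphi_1\big).
\end{align*}
We integrate the displayed $\p_x$ by parts. Up to terms of the form \eqref{Fa}, $\mc F^a[\varphi]$ then equals
\[
\int_\Omega\Big(\frac{3\e Q}{H^3}\chi'\p_z\varphi_1-\e\varphi_1\Big)+\int_\Sigma H\,\Gamma\varphi
=\e\int_\Omega\Big(\frac{3Q}{H^3}-1+H'\Big)\varphi_1=0,
\]
by \eqref{chi}, \eqref{trace} and $H'=G(H)$. This proves \eqref{Fa}.

By Lemma \ref{weight}, $|WH'|_0\le C\e^{-1/2}$ and $\|WH'\|_{L^1}\le C\e^{-1}$. The first bound gives $\|\mc F^a\|_{Y_0}\le C\e^{3/2}$. For $\varphi=\Pi\Psi$, the undifferentiated $\Psi$ occurs in \eqref{Fa} only with coefficient $\mc O(\e^3)$. Hence $[\mc F^a]\le C\e^{-1/2}\e^3\e^{-1}+C\e^2\e^{-1/2}\le C\e^{3/2}$.
\end{proof}

\subsection{Estimate on nonlinear terms}
\begin{proof}[Proof of Proposition \ref{nonlin}]
\emph{Step 1: product rules.} Let $\check f(\tau,\xi,z)$ be the Fourier transform of $f$ in $(t,x,y)$, and put
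\[
\|f\|_{\alpha,p}^2:=\iint\langle\tau\rangle^{2\alpha}\langle\xi\rangle^4\|\check f(\tau,\xi,\cdot)\|_{L^p(0,1)}^2\,d\xi\,d\tau.
\]
The space $H^2(\Sigma)$ is an algebra. On $\R$ we have $H^{5/8}\cdot H^\alpha\subset H^\alpha$ for $|\alpha|\le5/8$, and $H^{3/8}\cdot H^{3/8}\subset H^{1/8}$. These are convolution inequalities for the moduli of Fourier transforms. Combining them with H\"older's inequality in $z$, we get
\begin{align}\label{prod}
\|fg\|_{\alpha,p}\le C\|f\|_{5/8,\infty}\|g\|_{\alpha,p}\quad(|\alpha|\le\tfrac58),\qquad
\|fg\|_{1/8,1}\le C\|f\|_{3/8,2}\|g\|_{3/8,2}.
\end{align}
For time-independent functions we omit $\tau$ from the definition. The rules \eqref{prod} remain true if one or both factors are of this kind.

\smallskip
\emph{Step 2: the factors.} The interpolation inequality on $(0,1)$ gives
\begin{align}\label{agmon}
\langle\tau\rangle^{1/4}\|g\|_{L^\infty(0,1)}\le C\big(\|g\|_{H^1(0,1)}+|\tau|^{1/2}\|g\|_{L^2(0,1)}\big).
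\end{align}
By \eqref{laplace}, \eqref{agmon} and Lemma \ref{ext}(1), the following norms are at most $C\|(v,\eta)\|_\XX$:
\begin{center}
\begin{tabular}{lll}
type A: & $v,\ \nabla\mc E\eta$ & in $\|\cdot\|_{5/8,\infty}$,\\
type B: & $\nabla v,\ \nabla^2\mc E\eta,\ \mc E\eta_t,\ \nabla\mc E\eta_t$ & in $\|\cdot\|_{3/8,2}$,\\
type C: & $v_t$ & in $\|\cdot\|_{-1/8,2}$.
\end{tabular}
\end{center}
The same holds after multiplication by $e^{-\varrho t}W$, for $-\mu\le\varrho<1$. For time-independent pairs it holds with the norm of $X_0$, with or without $W$.

In particular, the Fourier transform in time of $e^{\mu t}Wv$ is integrable with values in $L^2\cap L^\infty(\Omega)$. By \eqref{XX}, $e^{\mu t}W\eta\in H^{7/8}(\R;H^3)$. The assertions about \eqref{asympt} now follow from the Riemann--Lebesgue lemma.

\smallskip
\emph{Step 3: volume terms.} The volume integrand of \eqref{F} is a polynomial in $J^{-1}$, $\sv$, $\varphi$ and derivatives of $\theta$, $\sv$, $\varphi$. Expand $J^{-1}=(\theta^a_z+\p_z\mc E\eta)^{-1}$ in a geometric series. The volume part of $\mc N$ becomes a sum of terms $\int_\Omega kP\overline\phi$, where $P$ is a monomial of degree $n\ge2$ in the above factors. The $C^3$ norms of the coefficients $k(x,z)$ of degree $n$ sum to at most $C^n$. Inspection of \eqref{F} shows that, besides factors of type A,
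\begin{itemize}
\item if $\phi$ is a component of $\nabla\varphi$, then $P$ has at most one factor, which is of type B;
\item if $\phi$ is a component of $\varphi$, then $P$ has either at most two factors, of type B, or a single factor of type C.
\end{itemize}
In the first case \eqref{prod} bounds $\|P\|_{3/8,2}$. In the second it bounds $\|P\|_{1/8,1}$ or $\|P\|_{-1/8,2}$.

Now move $k$ onto the test function, and use \eqref{agmon} for the latter in the $L^1$ case. Each of these three norms of $e^{-\varrho t}WP$ then controls
\[
\Big(\int_{\re\la=\varrho}\langle\la\rangle^{3/4}\|\hat\ell\|_{Y_\la}^2|d\la|\Big)^{1/2}
\]
for the corresponding functional $\ell[\varphi]=\int_\Omega kP\overline\phi$. Each monomial in the difference \eqref{N2} can be arranged to contain a factor coming from $V_1-V_2$. We put the weight $e^{-\varrho t}W$ on that factor. The terms of degree $n$ then contribute at most $C^nr^{n-1}\|V_1-V_2\|_\XX$.

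For the seminorm $[\hat\ell]$, where $|\la|\le1$, take $\varphi=\Pi\Psi$. The terms containing $\Psi_x$ or $\Psi_{xx}$ are bounded as above. The others contribute at most $C\e^{-1/2}\|k\|_{L^\infty}\|W\hat P(\la)\|_{L^1(\Omega)}$. Since $n\ge2$, we can write $e^{-\varrho t}WP=f_1f_2$, with $f_1$ bounded in $\|\cdot\|_{3/8,2}$ and $f_2$ bounded in $\|\cdot\|_{-1/8,2}$. For $|\tau|\le1$, the Cauchy--Schwarz inequality gives
\[
\|W\hat P(\varrho+i\tau)\|_{L^1}\le\int_\R\|\hat f_1(i\tau')\|\,\|\hat f_2(i\tau-i\tau')\|\,d\tau'\le C\|f_1\|_{3/8,2}\|f_2\|_{-1/8,2}.
\]
If one of $f_1,f_2$ is time-independent, the same bound holds for the norm in $L^2(|\tau|\le1)$. So the terms of degree $n$ contribute at most $\e^{-1/2}C^nr^{n-1}\|V_1-V_2\|_\XX$ to the norm of $\YY$.

\smallskip
\emph{Step 4: the surface term.} The surface part of $\mc N$ is $-\sigma\int_\Sigma\dv\mc K\,\overline{\Gamma\varphi}$. Here $\mc K$ is a convergent power series in $\nabla\eta$, starting at degree two, whose coefficients obey the same bounds as $k$. Each monomial is the trace of a monomial $P$ in $\nabla_\parallel\mc E\eta$. By \eqref{prod}, both $P$ and $\nabla P$ are bounded in $\|\cdot\|_{3/8,2}$. The trace theorem then bounds $\mc K$, and its weighted differences, in $H^{3/8}(\R;H^{5/2}(\Sigma))$. This controls the $Y_\la$ part of the norm. It also controls the seminorm, since $\Gamma\Pi\Psi=-\Psi_x/3$.

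Summing over $n\ge2$ for small $r_0$ proves \eqref{N2}. The same argument without $\tau$ proves \eqref{N1}. For \eqref{N3}, we apply the time-independent product rules at each $t\in[0,1]$ to the monomials and their $t$-derivatives. Each of these contains a factor coming from $U_2$, multiplied by $\zeta$, $\zeta'$ or $\zeta''$.
\end{proof}

Propositions \ref{lin}--\ref{nonlin} are now established, and with them Theorem \ref{mt}.

\begin{thebibliography}{99}
\bibitem{Be} J.~T. Beale, \emph{Large-time regularity of viscous surface waves}, Arch. Rational Mech. Anal. \textbf{84} (1984), 307--352.
\bibitem{Bj} T.~B. Benjamin, \emph{Wave formation in laminar flow down an inclined plane}, J. Fluid Mech. \textbf{2} (1957), 554--574.
\bibitem{DX} D.-Q. Deng and L.-D. Xu, \emph{Nonlinear stability of planar shock waves for the 3-D Boltzmann equation}, arXiv preprint, February 2024.
\bibitem{Go} J. Goodman, \emph{Nonlinear asymptotic stability of viscous shock profiles for conservation laws}, Arch. Rational Mech. Anal. \textbf{95} (1986), 325--344.
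\bibitem{KM} S. Kawashima and A. Matsumura, \emph{Asymptotic stability of traveling wave solutions of systems for one-dimensional gas motion}, Comm. Math. Phys. \textbf{101} (1985), 97--127.
\bibitem{KT} J. Koganemaru and I. Tice, \emph{Traveling wave solutions to the inclined or periodic free boundary incompressible Navier--Stokes equations}, J. Funct. Anal. \textbf{285} (2023).
\bibitem{KK} G. Kreiss and H.-O. Kreiss, \emph{Stability of systems of viscous conservation laws}, Comm. Pure Appl. Math. \textbf{51} (1998), 1397--1424.
\bibitem{LT} G. Leoni and I. Tice, \emph{Traveling wave solutions to the free boundary incompressible Navier--Stokes equations}, Comm. Pure Appl. Math. \textbf{76} (2023).
\bibitem{MN1} A. Matsumura and K. Nishihara, \emph{On the stability of travelling wave solutions of a one-dimensional model system for compressible viscous gas}, Japan J. Appl. Math. \textbf{2} (1985), 17--25.
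\bibitem{MN2} A. Matsumura and K. Nishihara, \emph{Asymptotic stability of traveling waves for scalar viscous conservation laws with non-convex nonlinearity}, Comm. Math. Phys. \textbf{165} (1994), 83--96.
\bibitem{Mei} C.~C. Mei, \emph{Nonlinear gravity waves in a thin sheet of viscous fluid}, J. Math. and Phys. \textbf{45} (1966), 266--288.
\bibitem{NTW} T. Nishida, Y. Teramoto and H.~A. Win, \emph{Navier--Stokes flow down an inclined plane: downward periodic motion}, J. Math. Kyoto Univ. \textbf{33} (1993), 787--801.
\bibitem{Sa} D.~H. Sattinger, \emph{On the stability of waves of nonlinear parabolic systems}, Adv. Math. \textbf{22} (1976), 312--355.
\bibitem{ST} N. Stevenson and I. Tice, \emph{Gravity driven traveling bore wave solutions to the free boundary incompressible Navier--Stokes equations}, arXiv preprint, 2025.
\bibitem{Ti} I. Tice, \emph{Asymptotic stability of shear-flow solutions to incompressible viscous free boundary problems with and without surface tension}, Z. Angew. Math. Phys. \textbf{69} (2018).
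\bibitem{Ue} H. Uecker, \emph{Self-similar decay of spatially localized perturbations of the Nusselt solution for the inclined film problem}, Arch. Ration. Mech. Anal. \textbf{184} (2007), 401--447.
\bibitem{Yih} C.-S. Yih, \emph{Stability of liquid flow down an inclined plane}, Phys. Fluids \textbf{6} (1963), 321--334.
\end{thebibliography}

\end{document}
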